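\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{ques}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\newtheorem{cex}[theo]{Counterexample}
\numberwithin{equation}{section}

\newcommand{\defini}{\textbf}
\newcommand{\G}{\mathscr G}
\newcommand{\Cl}{\mathscr C}
\newcommand{\En}{\mathcal E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ee}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\mathsf v}
\newcommand{\eps}{\varepsilon}

\title{Essential enhancements in every dimension and on one-ended graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a percolation configuration and a local rule that opens a few more vertices wherever it sees certain patterns. Let the rule act at each place with a tiny probability. Does the critical parameter move? Aizenman and Grimmett asserted in 1991 that it does whenever the rule is essential, that is, able to create a doubly infinite path. Balister, Bollob\'as and Riordan found a gap in the argument and left open the case of site percolation on $\Z^d$ for $d\ge4$. We prove the assertion in every dimension.

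More generally, on every one-ended quasi-transitive graph, a rule strictly lowers $p_c$ as soon as it can join two rays that move away from each other. For bond percolation, this covers all essential rules. For site percolation it does not, and we give an essential rule on a Cayley graph of $\Z^2$ that leaves $p_c$ unchanged. The proof replaces the missing combinatorial lemma by an inequality in expectation, valid for all measures of finite energy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Enhancements that lower $p_c$}
Our goal is Theorem~\ref{thm:enh}, which takes only a few definitions to state. Let $\G$ be a connected locally finite graph. We assume it to be \defini{quasi-transitive}, and fix a group $\Gamma$ of automorphisms with finitely many orbits on the vertex-set $V_\G$. The graph is \defini{one-ended} if deleting any finite set of vertices leaves exactly one infinite component. We write $d$ for the graph distance and $B_x(r)$ for the closed ball of centre $x$ and radius $r$.

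A \defini{configuration} is a set $\omega\subset V_\G$ of vertices, which are called open. Its connected components are called clusters. A \defini{ray} is a self-avoiding path $\rho=(\rho(n))_{n\ge0}$. Two rays \defini{diverge} if the distance between $\rho_1[n,\infty)$ and $\rho_2[n,\infty)$ tends to infinity with $n$.

An \defini{enhancement} of range $r$ attaches to each vertex $x$ and each configuration $\omega$ a set $\En_x(\omega)\subset B_x(r)$. This set depends only on $\omega\cap B_x(r)$, and $\En_{\gamma x}(\gamma\omega)=\gamma\En_x(\omega)$ for all $\gamma\in\Gamma$. No monotonicity in $\omega$ is required. Given a set $\alpha\subset V_\G$ of activated vertices, the enhanced configuration is
\[
\omega^\alpha:=\omega\cup\bigcup_{x\in\alpha}\En_x(\omega).
\]
The enhancement is \defini{essential} if, for some $x$ and $\omega$, there are two $\omega$-open rays that lie in different clusters of $\omega$ but in the same cluster of $\omega\cup\En_x(\omega)$. It is \defini{widely essential} if this can happen with two rays that diverge.

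For bond percolation the definitions are the same, except that configurations are sets of edges, and $\En_x$ reads and opens edges with both endpoints in $B_x(r)$. In both cases, $p_c$ denotes the critical parameter of the model without enhancement.

\begin{theo}\label{thm:enh}
Consider site or bond percolation on a one-ended quasi-transitive graph with $p_c<1$, and a widely essential enhancement. Let $\omega$ be a Bernoulli percolation of parameter $p$, and let $\alpha$ be an independent Bernoulli site percolation of parameter $s$.

Then there is $c>0$ such that, for every $s\in(0,1]$ and every $p>p_c-cs$, the configuration $\omega^\alpha$ almost surely has an infinite cluster.
\end{theo}

In two important situations, essential enhancements are automatically widely essential.

\begin{coro}\label{coro:Zd}
For every $d\ge2$, the conclusion of Theorem~\ref{thm:enh} holds for every essential enhancement of site percolation on the hypercubic lattice $\Z^d$.
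\end{coro}

\begin{coro}\label{coro:bond}
The conclusion of Theorem~\ref{thm:enh} holds for every essential enhancement of bond percolation on a one-ended quasi-transitive graph with $p_c<1$.
\end{coro}

\begin{rema}
The usual definition of an essential enhancement \cite{ag,bbr} asks for some $\omega$ with no doubly infinite self-avoiding open path such that $\omega\cup\En_x(\omega)$ has one. It implies ours. Indeed, the two tails of the new path are disjoint $\omega$-open rays. If they were in the same cluster of $\omega$, a shortest open path between them would produce a doubly infinite path in $\omega$.
\end{rema}

\begin{rema}
The condition $p_c<1$ is no restriction: one-ended quasi-transitive graphs have superlinear growth, so it follows from \cite{dgrsy}. The other assumptions matter. Section~\ref{sec:var} shows that neither the word ``widely'' nor one-endedness can be removed from Theorem~\ref{thm:enh}.
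\end{rema}

\subsection{General background regarding strict inequalities}
Weak inequalities between critical parameters usually come from a coupling, whereas strict ones are much harder to get. Following work of Menshikov \cite{men}, Aizenman and Grimmett \cite{ag} proposed a general principle: every essential enhancement of percolation on a lattice strictly lowers $p_c$. Their method became the standard route to strict inequalities; see \cite[Chapter~3]{gri}.

The method has two parts. The probabilistic part compares the derivatives in $p$ and in $s$ of a connection probability. The combinatorial part asserts that any configuration with a pivotal vertex can be modified nearby so that the enhancement becomes pivotal. Balister, Bollob\'as and Riordan \cite{bbr} observed that the combinatorial lemma of \cite{ag} is false as stated. They recovered the principle for site percolation on the square, triangular and cubic lattices, and for bond percolation on $\Z^d$. They left open the general case, including site percolation on $\Z^d$ for $d\ge4$. Corollary~\ref{coro:Zd} settles the latter. Theorem~\ref{thm:enh} and Counterexample~\ref{cex:tunnel} describe what happens on other lattices.

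On the more general graphs considered since \cite{bs}, the results that we know of concern specific enhancements. Grimmett and Li \cite{gl} treat the addition of diagonals to one-ended quasi-transitive plane graphs. Martineau and Severo \cite{ms} design an enhancement in order to prove that $p_c$ increases strictly under quotients; see \cite{lxz} for an inhomogeneous version. Martineau, Poudevigne-Auboiron and Rax \cite{mpr} reprove the bond case of \cite{ms} with couplings on disjoint cells. They recall that the general theory of enhancements is incomplete, and they ask whether their own method can reach site percolation. Their paper was our starting point.

\subsection{Doing without the combinatorial lemma}
The difficulty is specific to site percolation. To install the enhancement at a pivotal vertex, one must reroute two open paths that are not allowed to be adjacent. They may arrive side by side, each blocking every exit of the other. On some graphs they can travel in this way for an arbitrarily long time, and no local modification separates them.

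We therefore do not try to treat every pivotal vertex. We prove that those which cannot be treated account for at most half of the expected number of pivotal vertices. This is the content of Theorem~\ref{thm:main}, which mentions no enhancement and assumes neither independence nor symmetry. To our knowledge, this step is new. The rest of the proof combines the differential inequality of \cite{ag} with a Menger-type theorem for two induced paths \cite{ahjkw,gp}.

\subsection*{Structure of the paper}
Section~\ref{sec:main} is devoted to Theorem~\ref{thm:main}. In Section~\ref{sec:app}, we deduce from it Theorem~\ref{thm:enh} and its corollaries; only the statement of Theorem~\ref{thm:main} and the vocabulary of Section~\ref{sec:statement} are needed there. Section~\ref{sec:var} contains two counterexamples and a question, and can be read right after this introduction.

\section{Main theorem on pivotal vertices}\label{sec:main}

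\subsection{Statement}\label{sec:statement}
For $A\subset V_\G$, let $N_r(A)$ be the set of vertices at distance at most $r$ from $A$. Let $\partial A$ be the set of vertices of $A$ that have a neighbour outside $A$.

Let $h:\mathbb N\to\mathbb N$ satisfy $h(k)>k$ for all $k$. An infinite connected graph is \defini{uniformly one-ended}, with modulus $h$, if the following holds for every vertex $z$ and every $k$. Whenever two paths each visit both $B_z(k)$ and the complement of $B_z(h(k))$, some path contained in the annulus $B_z(h(k))\setminus B_z(k)$ meets both of them.

\begin{exem}\label{ex:unif}
One-ended quasi-transitive graphs are uniformly one-ended. Let $I$ be the infinite component of the complement of $B_z(k)$. Take $h(k)$ so large that $B_z(h(k))$ contains all other components, and that the vertices of $I$ at distance $k+1$ from $z$ are connected to each other inside $I\cap B_z(h(k))$. Each of the two paths contains one of these vertices. As there are finitely many orbits, $h(k)$ can be chosen independently of $z$.
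\end{exem}

In the whole of Section~\ref{sec:main}, the graph $\G$ is uniformly one-ended with modulus $h$, and its degrees are at most $\Delta$. Balls of radius $r$ then have at most $\vol(r):=\Delta^{r+1}$ vertices. We fix two disjoint nonempty sets $S,T\subset V_\G$ such that $V_\G\setminus(S\cup T)$ is finite, and we consider only configurations containing $S\cup T$.

Let $\Pp$ be a probability measure on these configurations with \defini{$\eps$-finite energy}. This means that each vertex outside $S\cup T$ is open with conditional probability in $[\eps,1-\eps]$, given the states of all other vertices. Suppose that $K$ is disjoint from $S\cup T$, and that each configuration of an event $\mathcal H$ can be turned into a configuration of $\mathcal H'$ by changes inside $K$. Conditioning on the outside of $K$ gives
\begin{equation}\label{eq:modif}
\Pp(\mathcal H)\le\eps^{-|K|}\,\Pp(\mathcal H').
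\end{equation}

Consider a configuration with no open path from $S$ to $T$. A vertex is \defini{red} if an open path joins it to $S$, and \defini{green} if an open path joins it to $T$.
\begin{itemize}
\item A \defini{contact} is a closed vertex with a red neighbour and a green neighbour. In other words, it is a closed pivotal vertex.
\item A vertex $y$ is an \defini{$m$-gate} if $B_y(m)$ is disjoint from $S\cup T$ and contains exactly two open vertices, one red and one green, at distance $2m$ from each other.
\end{itemize}
Configurations with an open path from $S$ to $T$ have neither contacts nor gates. At a gate, the two colours end at opposite points of an otherwise closed ball, which leaves plenty of room for local constructions.

\begin{theo}\label{thm:main}
Let $m\ge1$. There are constants $A$ and $D$, depending only on $(\Delta,h,\eps,m)$, such that
\[
\sum_x\Pp(x\text{ is a contact})\le A\sum_y\Pp(y\text{ is an $m$-gate})+2\sum_{x\,:\,d(x,S\cup T)\le D}\Pp(x\text{ is a contact}).
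\]
\end{theo}

\subsubsection*{Informal overview of the proof}
Surround a contact by a thick connected region, and look at where the two colours first enter it. If they do so far from each other, we can build a gate (Section~\ref{sec:far}). If this fails for all regions, the contact lies behind a long succession of bottlenecks. Each bottleneck has a fixed chance of stopping the succession (Section~\ref{sec:one}), so a given succession is exponentially unlikely.

This does not suffice, because exponentially many contacts may lie behind the same first bottleneck. We organise the regions into a family tree and weight each of them by the size of its fresh boundary (Section~\ref{sec:tree}). One step creates only a bounded amount of boundary, while one-endedness forces all relevant regions to have a lot of it already. Branching is thus too slow to make up for the stopping.

\subsection{The case of distant entrances}\label{sec:far}
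From now on, $L:=2m+3$. For $K$ disjoint from $S\cup T$, let $\Cl(K)$ be the set of vertices joined to $S\cup T$ by an open path that avoids $K$. An \defini{entrance} of $K$ is an open vertex of $K$ with a neighbour in $\Cl(K)$. On any open path from $S\cup T$ to $K$, the first vertex in $K$ is an entrance. We call $K$ \defini{narrow} if its set of entrances is nonempty and has diameter at most $6L$. Note that the entrances of $N_L(Y)$ are at distance exactly $L$ from $Y$.

\begin{lemm}\label{lem:far}
Let $Y$ be a connected set such that $K:=N_L(Y)$ is disjoint from $S\cup T$. Consider a configuration in which $Y$ contains a contact and $K$ is not narrow. Then one can change the configuration inside $K$ so that some vertex of $K$ becomes an $m$-gate.
\end{lemm}

\begin{proof}
Since $Y$ contains a contact, $K$ has entrances of both colours. There are a red entrance $a$ and a green entrance $b$ with $d(a,b)>3L$, for otherwise any two entrances would be within distance $6L$.

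Let $P_b$ be a geodesic from $b$ to $Y$. Start from $a$, follow a geodesic to $Y$, then walk inside $Y$ towards the endpoint of $P_b$. Stop at the first vertex $u_0$ at distance $2m+2$ from $P_b$, and call $P_a$ the path obtained. The initial geodesic stays at distance more than $L$ from $P_b$, so $u_0\in Y$. Moreover, $d(P_a,P_b)=2m+2$.

Take a geodesic of length $2m+2$ from $u_0$ to $P_b$. Let $y$ be its midpoint, $u$ its second vertex and $v$ its last but one. The ball $B_y(m)$ is contained in $N_{L-1}(Y)$. It misses $P_a\cup P_b$, since $y$ is within distance $m+1$ of both paths.

Open $P_a\cup\{u\}$ and $P_b\cup\{v\}$, and close the rest of $K$. These two sets are connected, and the distance between them is at least $2m\ge2$. Apart from $a$ and $b$, their vertices lie in $N_{L-1}(Y)$ and so have no neighbour outside $K$. Consequently, the formerly red vertices outside $K$, together with $P_a\cup\{u\}$, form a set with no open neighbour outside itself. This set contains $S$ and misses $T$, so there is still no open path from $S$ to $T$. As $a$ and $b$ were entrances, they keep their colours. Hence $u$ is red, $v$ is green, and $y$ is an $m$-gate.
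\end{proof}

\subsection{The case of one bottleneck}\label{sec:one}
Set $W(K):=N_1(\Cl(K))$. Two configurations that agree on the set $W(K)\setminus K$ of one of them have the same $\Cl(K)$. If they agree on all of $W(K)$, they also have the same entrances. An event is \defini{revealed by $K$} if, whenever it contains a configuration $\omega$, it contains every configuration that agrees with $\omega$ on the set $W(K)$ of $\omega$. Put
\[
\eta:=\eps^{\vol(6L)+1}.
\]

\begin{lemm}\label{lem:one}
Let $K$ and $K'$ be disjoint from $S\cup T$, and let $\mathcal H$ be an event revealed by $K$. Assume that on $\mathcal H$, the set $K'$ is disjoint from $\Cl(K)$ and contains no entrance of $K$. Then $\mathcal H$ is revealed by $K'$, and
\[
\Pp(\mathcal H\cap\{K'\text{ is narrow}\})\le(1-\eta)\,\Pp(\mathcal H).
\]
\end{lemm}

\begin{proof}
On $\mathcal H$, we have $\Cl(K)\subset\Cl(K')$, hence $W(K)\subset W(K')$. This gives the first claim.

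Let $\Pi:=(K'\cap W(K'))\setminus W(K)$. An open vertex of $W(K)$ either belongs to $\Cl(K)$ or is an entrance of $K$, so on $\mathcal H$ it is not in $K'$. Thus, on $\mathcal H$, the entrances of $K'$ are exactly the open vertices of $\Pi$.

Given $\omega\in\mathcal H$, consider the cylinder of all configurations that agree with $\omega$ on $W(K')\setminus\Pi$. This set of vertices contains both $W(K)$ and $W(K')\setminus K'$. Therefore all configurations of the cylinder lie in $\mathcal H$ and have the same $\Cl(K)$, $\Cl(K')$ and $\Pi$. It follows that these cylinders partition $\mathcal H$.

Condition on one of them. If $|\Pi|\le\vol(6L)$, then with probability at least $\eta$ all of $\Pi$ is closed, and $K'$ has no entrance. Otherwise, with probability at least $\eta$, more than $\vol(6L)$ vertices of $\Pi$ are open, and the set of entrances has diameter larger than $6L$. In either case $K'$ is not narrow.
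\end{proof}

\subsection{From one bottleneck to a family tree}\label{sec:tree}
We first choose the constants. Take an integer $\Phi\ge1$ such that
\[
\kappa:=(1-\eta)\Big(1+\frac{\vol(7L+1)}{\Phi}\Big)<1.
\]
Define $k_0:=15L$ and $k_{i+1}:=h(k_i)$, and set $j:=k_\Phi$ and $j':=2j+9L$. Let $R\ge j+7L$ be an integer, to be chosen at the very end. None of the previous constants depends on it. Fix also an enumeration of $V_\G$, so that we may speak of the first entrance of a set.

Let $w$ be a vertex with $d(w,S\cup T)>5R$, and let $K_w:=B_w(6L)$. Let $\mathcal M_w$ be the event that no open path avoiding $K_w$ joins $S$ to $T$, but that each of $S$ and $T$ is joined by such a path to a neighbour of $K_w$. This event is revealed by $K_w$. When it occurs, close all of $K_w$ and then open its vertices one at a time. At some point $S$ gets connected to $T$, and just before that there is a contact in $K_w$. By \eqref{eq:modif},
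\begin{equation}\label{eq:Mw}
\Pp(\mathcal M_w)\le\eps^{-\vol(6L)}\sum_{x\in K_w}\Pp(x\text{ is a contact}).
\end{equation}

We now define the \defini{family tree} of $w$, whose individuals are connected sets of vertices. It is empty unless $\mathcal M_w$ occurs. On $\mathcal M_w$, put
\[
Y^*:=B_w(3R)\setminus N_L\big(\Cl(K_w)\cup K_w\big),\qquad O:=\partial Y^*\setminus B_w(j').
\]
We think of $O$ as the old boundary, and give to a set $Y$ the \defini{weight} $b(Y):=|\partial Y\setminus O|$.
\begin{itemize}
\item Generation $0$ consists of the connected components of $Y^*$.
\item An individual $Y$ is \defini{fertile} if $N_L(Y)$ is narrow and $b(Y)\ge\Phi$. In that case, let $a_Y$ be the first entrance of $N_L(Y)$. The children of $Y$ are the connected components of $Y\setminus B_{a_Y}(7L)$. Other individuals have no children.
\end{itemize}
Let $Z_g$ be the total weight of generation $g$.

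\begin{lemm}\label{lem:decay}
For every $g\ge0$, we have $\Ee[Z_g]\le\vol(j')\,\kappa^g\,\Pp(\mathcal M_w)$.
\end{lemm}

\begin{proof}
The components of $Y^*$ are disjoint and their boundaries lie in $\partial Y^*$, so $Z_0\le\vol(j')\mathbf 1_{\mathcal M_w}$.

The children of a fertile individual $Y$ are disjoint, and their boundaries lie in $\partial Y\cup B_{a_Y}(7L+1)$. Their total weight is thus at most $b(Y)+\vol(7L+1)$. As $b(Y)\ge\Phi$, we obtain
\begin{equation}\label{eq:growth}
Z_{g+1}\le\Big(1+\frac{\vol(7L+1)}{\Phi}\Big)\sum_{Y\text{ in generation }g}b(Y)\,\mathbf 1_{\{N_L(Y)\text{ is narrow}\}}.
\end{equation}

Fix deterministic sets $O_0$ and $Y_0,\dots,Y_g\subset B_w(3R)$. For $i\le g$, let $\mathcal H_i$ be the event that $\mathcal M_w$ occurs, that $O=O_0$, and that $Y_0,\dots,Y_i$ is a line of descent starting in generation $0$. Write $K^{-1}:=K_w$ and $K^i:=N_L(Y_i)$. We claim that Lemma~\ref{lem:one} applies to $(K^{i-1},K^i,\mathcal H_i)$ for every $i\le g$.

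For $i=0$, the event $\mathcal H_0$ is revealed by $K_w$. On this event, $K^0$ is disjoint from $\Cl(K_w)\cup K_w$, by definition of $Y^*$.

Assume the claim for $i-1$. Then $\mathcal H_{i-1}$ is revealed by $K^{i-1}$. So is $\mathcal H_i$, because the additional conditions depend only on the entrances of $K^{i-1}$. On $\mathcal H_i$, the set $K^i$ is contained in $K^{i-1}$, hence disjoint from $\Cl(K^{i-1})$. It is also at distance more than $6L$ from $a_{Y_{i-1}}$, so it contains no entrance of the narrow set $K^{i-1}$. This proves the claim.

In particular, $\Pp(\mathcal H_g\cap\{K^g\text{ is narrow}\})\le(1-\eta)\Pp(\mathcal H_g)$. Multiply by $|\partial Y_g\setminus O_0|$ and sum over all choices of $O_0,Y_0,\dots,Y_g$. Together with \eqref{eq:growth}, this yields $\Ee[Z_{g+1}]\le\kappa\,\Ee[Z_g]$.
\end{proof}

A contact $x$ is \defini{stuck} if $d(x,S\cup T)>7R$ and if $N_L(Y)$ is narrow for every connected set $Y$ with $x\in Y\subset B_x(5R)$. In particular, $B_x(R+L)$ is then narrow. We call its first entrance $w$ the \defini{base} of $x$. It satisfies $d(x,w)=R+L$ and $d(w,S\cup T)>5R$. Put
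\[
g_R:=\frac{R-j}{7L}-2.
\]

\begin{lemm}\label{lem:stuck}
Let $x$ be a stuck contact with base $w$. Then the family tree of $w$ has a fertile individual $Y$, in some generation $g>g_R$, such that $d(x,a_Y)\le j+7L$.
\end{lemm}

\begin{proof}
The ball $B_x(R+L)$ has entrances of both colours, and all its entrances lie in $K_w$. Hence $\mathcal M_w$ occurs, and $\Cl(K_w)$ is disjoint from $B_x(R+L)$. It follows that
\begin{equation}\label{eq:ball}
B_x(R-7L)\subset Y^*.
\end{equation}
Let $Y_0\supset Y_1\supset\cdots$ be the successive individuals that contain $x$, for as long as they exist. They are connected and contained in $B_w(3R)\subset B_x(5R)$. Since $x$ is stuck, every $N_L(Y_g)$ is narrow. The key point is the following implication:
\begin{equation}\label{eq:big}
B_x(j)\subset Y_g\quad\Longrightarrow\quad b(Y_g)\ge\Phi.
\end{equation}

To prove it, follow a geodesic from $x$ to $w$, and let $z$ be its first vertex outside $Y_g$. This vertex exists because $w\notin Y^*$, and it satisfies $d(x,z)>j$. We check that some path avoiding $Y_g$ goes from $S\cup T$ to $B_z(15L)$. Recall that $z$ has a neighbour in $Y_g$.
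\begin{itemize}
\item Suppose that $z\notin Y_0$. Then $z\notin Y^*$, so \eqref{eq:ball} gives $d(z,w)<8L$. On $\mathcal M_w$, the set $\Cl(K_w)$ contains a path from $S$ to a vertex within distance $6L+1$ of $w$. This path avoids $Y^*$.
\item Otherwise, $z\in Y_{i-1}\setminus Y_i$ for some $1\le i\le g$. Then $z$ is within distance $7L$ of the entrance $a_{Y_{i-1}}$. This entrance is reached from $S\cup T$ by a path that avoids $Y_{i-1}$.
\end{itemize}

We thus have two paths that visit both $B_z(k_0)$ and the complement of $B_z(j)$. One is the path just found, which avoids $Y_g$. The other is the part of the geodesic that precedes $z$, which lies in $Y_g$. By uniform one-endedness, for each $0\le i<\Phi$, the annulus $B_z(k_{i+1})\setminus B_z(k_i)$ contains a path meeting both $Y_g$ and its complement. It therefore contains a vertex of $\partial Y_g$. This provides $\Phi$ distinct vertices of $\partial Y_g$ in $B_z(j)$.

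None of them belongs to $O$. Indeed, if $d(z,w)\le j+9L$, they lie in $B_w(j')$. If not, then $d(x,z)<R-j-8L$, so $B_z(j+1)\subset Y^*$ by \eqref{eq:ball}, and they do not lie in $\partial Y^*$. This proves \eqref{eq:big}.

By \eqref{eq:ball}, the set $Y_0$ contains $B_x(j)$. If $Y_g$ contains $B_x(j)$, then it is fertile by \eqref{eq:big}. If in addition $d(x,a_{Y_g})>j+7L$, then $Y_{g+1}$ exists and contains $B_x(j)$. Children are strictly smaller than their parent, so we eventually reach a fertile $Y_g$ with $d(x,a_{Y_g})\le j+7L$.

It remains to bound $g$ from below. If $Y_i$ contains $B_x(r)$, then $d(x,a_{Y_i})>r$, so $Y_{i+1}$ contains $B_x(r-7L)$. By induction, $Y_g$ contains $B_x(R-7L(g+1))$, where balls of negative radius are empty. Hence $R-7L(g+1)<d(x,a_{Y_g})\le j+7L$, which means that $g>g_R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Sigma:=\sum_x\Pp(x\text{ is a contact})$, which is finite. Generation $g$ has at most $Z_g$ fertile individuals. By Lemma~\ref{lem:stuck}, the number of stuck contacts with base $w$ is therefore at most $\vol(j+7L)\sum_{g>g_R}Z_g$. Take expectations, apply Lemma~\ref{lem:decay} and \eqref{eq:Mw}, and sum over $w$. We get
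\[
\sum_x\Pp(x\text{ is a stuck contact})\le\frac{\vol(j+7L)\,\vol(j')\,\vol(6L)}{(1-\kappa)\,\eps^{\vol(6L)}}\;\kappa^{g_R}\;\Sigma.
\]
In the factor multiplying $\Sigma$, only $\kappa^{g_R}$ depends on $R$, and it tends to $0$. We choose $R$ so that this factor is at most $1/2$, and set $D:=7R$.

Now let $x$ satisfy $d(x,S\cup T)>D$. If $x$ is a contact that is not stuck, Lemma~\ref{lem:far} shows that changes inside $B_x(6R)$ can create an $m$-gate in this ball. By \eqref{eq:modif}, the probabilities of these events, summed over $x$, total at most $\vol(6R)\,\eps^{-\vol(6R)}\sum_y\Pp(y\text{ is an $m$-gate})$.

Every contact is stuck, or of the kind just considered, or within distance $D$ of $S\cup T$. The theorem follows, with $A:=2\,\vol(6R)\,\eps^{-\vol(6R)}$.\qed

\section{Application of Theorem~\ref{thm:main} to enhancements}\label{sec:app}

\subsection{Linking two rays to the ends of a geodesic}
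Two paths are \defini{apart} if they are disjoint and no edge joins them. We use the following theorem of Albrechtsen, Huynh, Jacobs, Knappe and Wollan \cite{ahjkw}, also obtained by Georgakopoulos and Papasoglu \cite{gp}.

\begin{theo}[\cite{ahjkw,gp}]\label{thm:menger}
There is a universal integer $k_*$ with the following property. Let $\mathscr H$ be a finite graph and let $X,X'$ be two sets of vertices. Then either there are two paths from $X$ to $X'$ that are apart, or some ball of $\mathscr H$ of radius $k_*$ meets every path from $X$ to $X'$.
\end{theo}

The next lemma will rule out the second alternative.

\begin{lemm}\label{lem:link}
Let $\G$ be locally finite and uniformly one-ended, and let $0\le k<m_0$ be integers. There is $m>m_0$ such that the following holds.

Let $y$ be the midpoint of a geodesic of length $2m$ with endpoints $u$ and $v$, and let $U\subset B_y(m_0-1)$. Let $\rho_1$ and $\rho_2$ be two rays that start in $B_y(m_0)$, avoid $U$, and are at distance more than $2k$ from each other. Let $\mathscr H$ be the subgraph induced on $(B_y(m-1)\setminus U)\cup\{u,v\}$. Then no ball of $\G$ of radius $k$ meets all paths of $\mathscr H$ from $\{\rho_1(0),\rho_2(0)\}$ to $\{u,v\}$.
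\end{lemm}

\begin{proof}
Set $m_1:=h(m_0)+2k$ and $m:=h(m_1)+2$. Consider the following three pairs of subsets of $\mathscr H$:
\begin{itemize}
\item the two rays, each stopped at its first vertex outside $B_y(h(m_1))$;
\item the two pieces of the geodesic that lie outside $B_y(m_0-1)$;
\item the two annuli $B_y(h(m_i))\setminus B_y(m_i)$, for $i\in\{0,1\}$.
\end{itemize}
In each pair, the two sets are at distance more than $2k$. A ball of radius $k$ thus misses one of the stopped rays, one of the pieces and one of the annuli. That annulus contains a path meeting both that ray and that piece, and we obtain a path that avoids the ball.
\end{proof}

\subsection{Step 1: reduction to switches on disjoint blocks}
We begin the proof of Theorem~\ref{thm:enh} with the site case. Let $x$, $\omega_*$, $\rho_1$ and $\rho_2$ witness that the enhancement is widely essential. Put
\[
Q:=B_x(r),\qquad\xi:=\omega_*\cap Q,\qquad\xi':=\xi\cup\En_x(\omega_*).
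\]
Choose a maximal family of pairwise disjoint translates of $Q$ under $\Gamma$, and call them \defini{blocks}. For each block, fix $\gamma\in\Gamma$ such that the block is $\gamma Q$. By maximality and quasi-transitivity, every vertex is within bounded distance of a block.

To \defini{switch} the block $\gamma Q$ means the following: if the configuration there is exactly $\gamma\xi$, replace it by $\gamma\xi'$, and otherwise do nothing. Distinct blocks have distinct centres $\gamma x$. Hence, for $t\le s$, switching each block of $\omega$ independently with probability $t$ gives a configuration that can be coupled to lie inside $\omega^\alpha$. From now on we use only the switches, which have the advantage of not interacting.

Bond percolation on $\G$ is site percolation on its line graph. That graph is again one-ended, $\Gamma$ acts on it with finitely many orbits, and diverging rays give diverging rays. Taking for $Q$ the set of edges of $B_x(r)$, we are in the same situation as above. The next two steps therefore cover both cases.

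\subsection{Step 2: installing a switch in a gate}

\begin{lemm}\label{lem:install}
There is $m\ge1$ such that the following holds. Let $y$ be the midpoint of a geodesic of length $2m$ with endpoints $u$ and $v$. Then there are a block $\gamma Q\subset B_y(m-1)$ and a set $\zeta\subset B_y(m-1)$ with $\zeta\cap\gamma Q=\gamma\xi$, such that $u$ and $v$ are connected in $\zeta\cup\gamma\xi'\cup\{u,v\}$ but not in $\zeta\cup\{u,v\}$.
\end{lemm}

\begin{proof}
Discarding initial segments, we may assume that $\rho_1$ and $\rho_2$ are at distance more than $2k_*+1$. We may also assume that they are \defini{induced}, meaning that only consecutive vertices are adjacent. Indeed, always jumping to the last neighbour along a ray extracts an induced ray from it.

Take a finite set $F_0$, with $\xi\subset F_0\subset\omega_*$, such that $\rho_1(0)$ and $\rho_2(0)$ are connected in $F_0\cup\xi'$. Take $n\ge1$ such that $\rho_1[n,\infty)$ and $\rho_2[n,\infty)$ avoid $N_1(F_0\cup Q)$. Define
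\[
F:=F_0\cup\rho_1[0,n-1]\cup\rho_2[0,n-1],\qquad x_i:=\rho_i(n),\qquad U:=N_1(F\cup Q)\setminus\{x_1,x_2\}.
\]
The tails $\rho_i[n,\infty)$ avoid $U$. The vertices $x_1$ and $x_2$ are connected in $F\cup\xi'\cup\{x_1,x_2\}$. They are not connected in $F\cup\{x_1,x_2\}$, because this set is contained in $\omega_*$.

There is $m_0>k_*$ such that, for every vertex $y$, some block $\gamma Q$ satisfies $\gamma(U\cup\{x_1,x_2\})\subset B_y(m_0-1)$. Let $m$ be given by Lemma~\ref{lem:link} for $k=k_*$ and this $m_0$; the lemma applies by Example~\ref{ex:unif}. Given $y$, $u$ and $v$, we may translate everything and assume that $\gamma$ is the identity.

Apply Lemma~\ref{lem:link} to $U$ and the two tails. A ball of $\mathscr H$ is contained in a ball of $\G$ of the same radius. So Theorem~\ref{thm:menger} provides two paths $P_1,P_2$ in $\mathscr H$, from $\{x_1,x_2\}$ to $\{u,v\}$, that are apart. Each of them contains exactly one of $x_1,x_2$ and exactly one of $u,v$.

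Let $\zeta:=(F\cup P_1\cup P_2)\setminus\{u,v\}$. The two paths avoid $U$, so they miss $Q$, and $x_1,x_2$ are their only vertices that can have a neighbour in $F$. Thus $\zeta\cap Q=\xi$, and a connection from $u$ to $v$ in $\zeta\cup\{u,v\}$ would give a connection from $x_1$ to $x_2$ in $F\cup\{x_1,x_2\}$, which is impossible. Once $\xi'$ is added, $x_1$ and $x_2$ are connected, and so are $u$ and $v$.
\end{proof}

\subsection{Step 3: the differential inequality}
This step follows \cite{ag}, with an extra sprinkling to absorb the last term of Theorem~\ref{thm:main}. Since degrees are bounded, $p_c>0$. Put
\[
I:=\Big[\frac{p_c}2,\frac{1+p_c}2\Big],\qquad\eps:=\frac12\Big(\frac{\min(p_c,1-p_c)}4\Big)^{|Q|}.
\]
Let $m$ be given by Lemma~\ref{lem:install}, and let $A$ and $D$ be given by Theorem~\ref{thm:main}. Fix a vertex $o$ and an integer $n>2D+2$. Take $S:=\{o\}$ and $T:=V_\G\setminus B_o(n)$. The \defini{margin} is the set of vertices outside $S\cup T$ at distance at most $D$ from $S\cup T$.

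For $p\in I$ and $t\in[0,1/2]$, let $\Pp_{p,t}$ be the law of the configuration built as follows, with all choices made independently.
\begin{enumerate}
\item Sample a Bernoulli percolation $\omega$ of parameter $p$.
\item Switch each block with probability $t$.
\item Open each vertex of the margin with probability $t$, and open all of $S\cup T$.
\end{enumerate}
Partition $V_\G\setminus(S\cup T)$ into \defini{cells}: the traces of the blocks, and the remaining single vertices. Under $\Pp_{p,t}$, the cells are independent. Each state of a cell has probability at least $\eps$, since it can be produced at the first stage and then left untouched. Hence $\Pp_{p,t}$ has $\eps$-finite energy.

Let $f(p,t)$ be the probability that an open path joins $S$ to $T$. It is a polynomial. Below, $A_1,A_2,A_3$ denote positive constants that do not depend on $n$, $p$ or $t$.

\subsubsection*{The derivative in $p$}
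Differentiate the law of one cell at a time. The probabilities of the states of a cell have bounded derivatives, which sum to zero. So a cell contributes at most a constant times the probability that, given the outside, the connection depends on the state of that cell. When it does, some state of the cell creates a contact in it. By \eqref{eq:modif},
\begin{equation}\label{eq:dp}
|\partial_pf|\le A_1\sum_x\Pp_{p,t}(x\text{ is a contact}).
\end{equation}

\subsubsection*{The derivative in $t$}
The connection event is increasing in the coins of stages (2) and (3). By Russo's formula, $\partial_tf$ is the sum of the probabilities that these coins are pivotal. The coin of a vertex $x$ of the margin is pivotal whenever $x$ is a contact.

For a block $\gamma Q$ disjoint from $S\cup T$, let $\mathrm{Piv}(\gamma Q)$ be the following event, which depends only on the outside of the block: $S$ is connected to $T$ if the block is filled with $\gamma\xi'$, but not if it is filled with $\gamma\xi$. The coin of the block is pivotal if this event occurs, if $\omega\cap\gamma Q=\gamma\xi$, and if no coin of stage (3) succeeds in the block. This has probability at least $\eps\,\Pp_{p,t}(\mathrm{Piv}(\gamma Q))$.

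Suppose that $y$ is an $m$-gate, with open vertices $u$ and $v$. Then $y$ is the midpoint of a geodesic from $u$ to $v$. Whatever we put in $B_y(m-1)$, the sets $S$ and $T$ become connected if and only if $u$ and $v$ become connected inside $B_y(m)$. Putting there the set $\zeta$ of Lemma~\ref{lem:install} makes $\mathrm{Piv}(\gamma Q)$ occur for some block contained in $B_y(m-1)$. By \eqref{eq:modif} again,
\begin{equation}\label{eq:dt}
\sum_y\Pp_{p,t}(y\text{ is an $m$-gate})+\sum_{x\text{ in the margin}}\Pp_{p,t}(x\text{ is a contact})\le A_2\,\partial_tf.
\end{equation}

\subsubsection*{Conclusion}
Theorem~\ref{thm:main}, \eqref{eq:dp} and \eqref{eq:dt} give $|\partial_pf|\le A_3\,\partial_tf$ on $I\times[0,1/2]$. Choose $c>0$ such that $2cA_3\le1$ and $[p_c-c,p_c+c]\subset I$.

Let $s\in(0,1]$. There is nothing to prove for $p>p_c$, so let $p\in(p_c-cs,p_c]$ and set $p_0:=p+cs>p_c$. The function $t\mapsto f(p_0-2ct,t)$ is nondecreasing on $[0,s/2]$. Therefore
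\[
f(p,s/2)\ge f(p_0,0)\ge\theta,
\]
where $\theta>0$ is the probability that $o$ lies in an infinite cluster of Bernoulli percolation of parameter $p_0$.

An open path from $S$ to $T$ contains a subpath from $B_o(D+1)$ to distance $n-D$ from $o$ that avoids both the margin and $S\cup T$. In the coupling of Step~1, this subpath is open in $\omega^\alpha$. Letting $n$ tend to infinity, we find that $\omega^\alpha$ has an infinite cluster with probability at least $\theta$. Changing $(\omega,\alpha)$ at finitely many places changes $\omega^\alpha$ at finitely many places, so this event is a tail event and has probability one. Theorem~\ref{thm:enh} is proved.\qed

\subsection{Proofs of the corollaries}
In both cases, we start from $x$, $\omega$, $\rho_1$ and $\rho_2$ witnessing that the enhancement is essential. We keep $\omega$ near $x$ and replace the tails of the rays by diverging ones. This shows that the enhancement is widely essential, so that Theorem~\ref{thm:enh} applies.

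\subsubsection{Proof of Corollary~\ref{coro:Zd}}
Take a finite set $F\subset\omega$ that contains $\omega\cap B_x(r)$ and is such that $\rho_1(0)$ and $\rho_2(0)$ are connected in $F\cup\En_x(\omega)$. Take $n$ such that $F\cup B_x(r)\subset[-n+1,n-1]^d$. Stop $\rho_i$ at its first vertex $a_i$ with $\|a_i\|_\infty=n$. Exactly one coordinate of $a_i$ is equal to $\pm n$; let $\nu_i$ be the corresponding outward unit vector. We keep open only $F$ and the two stopped rays, and we extend the rays as follows.
\begin{itemize}
\item If $\nu_1\ne\nu_2$, continue from $a_i$ with the vertices $a_i+k\nu_i$, for $k\ge1$.
\item If $\nu_1=\nu_2=\nu$, pick a signed coordinate vector $e$ with $\langle a_1-a_2,e\rangle>0$. It is orthogonal to $\nu$. Continue from $a_i$ with $a_i+\nu$ and $a_i+2\nu$. Then move forever in the direction $e$ if $i=1$, and in the direction $-e$ if $i=2$.
\end{itemize}
The $i$-th extension has no neighbour in $[-n,n]^d$ other than $a_i$. The vertices $a_1$ and $a_2$ lie in different clusters of $\omega$, so $\|a_1-a_2\|_1\ge2$. In both cases, the two extensions are therefore apart, and they diverge. The new rays lie in different clusters, and the enhancement at $x$ joins them.\qed

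\subsubsection{Proof of Corollary~\ref{coro:bond}}
Here $\rho_1$ and $\rho_2$ have no vertex in common. Take a path from $\rho_1(0)$ to $\rho_2(0)$ that is open in $\omega\cup\En_x(\omega)$, and let $U_0$ be the union of its vertex-set with $B_x(r)$. Take $n\ge1$ such that both tails $\rho_i[n,\infty)$ avoid $U_0$. Put $x_i:=\rho_i(n)$ and $U:=U_0\cup\rho_1[0,n-1]\cup\rho_2[0,n-1]$. Let $F$ consist of the $\omega$-open edges with both endpoints in $U_0$, together with the first $n$ edges of each ray.

By compactness, $\G$ contains a doubly infinite geodesic. Pick a vertex $y$ on it, and $m_0$ such that $U\cup\{x_1,x_2\}\subset B_y(m_0-1)$. Apply Lemma~\ref{lem:link} with $k=0$, taking for $u$ and $v$ the two vertices of the geodesic at distance $m$ from $y$. No single vertex separates $\{x_1,x_2\}$ from $\{u,v\}$ in $\mathscr H$. By Menger's theorem, two vertex-disjoint paths of $\mathscr H$ join these sets.

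Extend these paths along the geodesic beyond $u$ and $v$. We obtain two vertex-disjoint diverging rays that start at $x_1$ and $x_2$ and avoid $U$. Open their edges and those of $F$, and close all others. This configuration agrees with $\omega$ on the edges of $B_x(r)$. The two rays lie in different clusters because $F\subset\omega$, and the enhancement at $x$ joins them.\qed

\section{Variations on Theorem~\ref{thm:enh}}\label{sec:var}

\subsection{Essential is not enough}
Corollary~\ref{coro:Zd} depends on the choice of the generators of $\Z^d$. On general lattices, even vertex-transitive ones, the principle of Aizenman and Grimmett fails for site percolation.

\begin{cex}\label{cex:tunnel}
Let $\G$ be the Cayley graph of $\Z^2$ with generators $\pm(2,0)$, $\pm(0,1)$ and $\pm(1,1)$, and let $\Gamma$ be the group of translations. Define an enhancement by
\[
\En_0(\omega):=\begin{cases}\{(1,1)\}&\text{if }\omega\cap[-3,3]^2=\{0,1,2,3\}\times\{0\},\\ \varnothing&\text{otherwise.}\end{cases}
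\]
It is essential, in the sense of \cite{ag} as well as in ours. Indeed, the configuration $\{(i,0):i\ge0\}$ consists of two clusters, an even ray and an odd ray, and the vertex $(1,1)$ joins them. Nevertheless, for all $\omega$ and $\alpha$, if $\omega^\alpha$ has an infinite cluster, then so has $\omega$.

To see this, suppose that the rule adds $(1,1)$. The neighbours of $(0,0)$, $(1,0)$ and $(1,1)$ lie in $[-2,3]\times[-1,2]$. A vertex added in this rectangle comes from a centre $z\in[-3,2]\times[-2,1]$ such that $z$ is open and $z-(1,0)$ is closed, which forces $z=0$. So in $\omega^\alpha$, the open neighbours of $(1,1)$ are $(0,0)$ and $(1,0)$, and the only other open neighbours of these two vertices are $(2,0)$ and $(3,0)$ respectively.

An infinite cluster of $\omega^\alpha$ contains an induced ray. Suppose that this ray goes through an added vertex that is not its starting point; up to translation, this vertex is $(1,1)$. Follow the ray in both directions, from $(0,0)$ and from $(1,0)$, for as long as it makes steps equal to $(2,0)$. This gives two runs on the horizontal axis, at least one of which is finite. Let $(n,0)$ be the last vertex of the run that stops further to the left.

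If the ray went on beyond $(n,0)$, we would have $n\ge2$ and the next vertex would be off the axis. But every neighbour of $(n,0)$ off the axis is adjacent to $(n-1,0)$ or to $(n+1,0)$, and both belong to the other run. This is impossible in an induced ray. Hence the ray starts at $(n,0)$, and it is horizontal until it reaches $(1,1)$. This can happen for at most one added vertex, so a tail of the ray is open in $\omega$.
\end{cex}

\subsection{Beyond one-ended graphs}
One-endedness was used twice, to bound weights from below in Lemma~\ref{lem:stuck} and to reroute paths in Lemma~\ref{lem:link}. It cannot be dropped.

\begin{cex}
Consider bond percolation on the $3$-regular tree, and let $\Gamma$ be the stabiliser of an end. Each vertex then has one parent and two children. The rule at $x$ is the following: if the edge to the parent is closed and exactly one of the two edges to the children is open, then open the other one. This enhancement is widely essential, as it can join two descending rays.

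Let $p<1$. An edge is closed in $\omega^\alpha$ as soon as it and its sibling are closed in $\omega$. So almost surely no ray of $\omega^\alpha$ ascends forever, and every ray of $\omega^\alpha$ eventually descends. Along a descending ray, an added edge never follows an $\omega$-open edge. Finally, each vertex has at most one added edge below it, and only when exactly one of its two lower edges is $\omega$-open. These last events are independent and have probability at most $1/2$, so almost surely no descending ray consists of added edges. Thus every ray of $\omega^\alpha$ has an $\omega$-open tail, and the critical parameter does not move.
\end{cex}

In this example, the group $\Gamma$ singles out a direction, and its closure is not unimodular. We do not know whether this is the only obstruction.

\begin{ques}
Does Theorem~\ref{thm:enh} hold on quasi-transitive graphs with infinitely many ends, provided that $\Gamma$ is a closed unimodular group of automorphisms?
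\end{ques}

\end{document}
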